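\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\Qbar}{{\overline{\mathbb Q}}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\nr}{{\mathrm{nr}}}
\newcommand{\sm}{{\mathrm{sm}}}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
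\DeclareMathOperator{\PGL}{PGL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}

\title[The integral Hodge conjecture on Fano fourfolds]{Failure of the integral Hodge conjecture on Fano fourfolds at the prime $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the integral Hodge conjecture can fail on a smooth Fano fourfold of Picard rank one, even after inverting $2$. We construct double covers $X$ of $\bP^4$, branched along smooth octics and defined over $\bQ$, carrying an integral Hodge class of degree $4$ that has order $3$ modulo algebraic classes. The octic comes from an invariant of four elements of the exceptional Jordan algebra, and the obstruction is an unramified class in $H^3(\bC(X),\bZ/3)$ built from a central simple algebra of degree $3$.
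\end{abstract}

\maketitle

%****************************************************************************
\section{Introduction}

Let $X$ be a smooth projective variety over $\bC$. Write $\Hdg^{2i}(X,\bZ)$ for the group of integral Hodge classes of degree $2i$, and $H^{2i}(X,\bZ)_{\mathrm{alg}}$ for the subgroup generated by classes of subvarieties. We say that $X$ satisfies the \defi{integral Hodge conjecture} in degree $2i$ if the group
\[
Z^{2i}(X) := \Hdg^{2i}(X,\bZ)/H^{2i}(X,\bZ)_{\mathrm{alg}}
\]
is trivial. Examples of Atiyah and Hirzebruch~\cite{AH} and of Koll\'ar~\cite{Kollar} show that this group can be nontrivial, so the problem is to find the classes of varieties for which it vanishes. The group $Z^4(X)$ is of particular interest because it is a stable birational invariant.

Voisin proved that $Z^4(X)=0$ for uniruled threefolds~\cite{Voisin06}, and raised the question for rationally connected varieties of higher dimension~\cite{Voisin07}. Colliot-Th\'el\`ene and Voisin~\cite{CTV} identified $Z^4(X)$, for such varieties, with the third unramified cohomology group. The unirational sixfolds of Colliot-Th\'el\`ene and Ojanguren~\cite{CTO} thereby became counterexamples. Schreieder later found unirational counterexamples of dimension four, with classes of order $2$~\cite{Schreieder19}, and unramified classes of other orders on rationally connected varieties of higher dimension~\cite{Schreieder21}. All of these varieties are obtained by resolving the singularities of a fibration, a process that gives no control over the anticanonical class.

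For \defi{Fano} fourfolds, i.e., smooth projective fourfolds with $-K_X$ ample, the results in the literature go in the other direction. H\"oring and Voisin showed that $Z^6(X)$ always vanishes~\cite{HV}, which leaves only degree $4$. There the conjecture holds for cubic fourfolds, by Voisin~\cite{Voisin07}, and for Gushel--Mukai fourfolds, by Perry~\cite{Perry}. Does it hold for every Fano fourfold? If not, is the failure confined to the prime $2$, as in the fourfolds of~\cite{Schreieder19}? We have found no counterexample to either statement in the literature. In this paper we answer the second question, and hence the first, in the negative.

\begin{theorem}
\label{thm: main}
There exist Fano fourfolds $X$ of Picard rank $1$, defined over $\bQ$, such that $Z^4(X_\bC)$ contains an element of order $3$.

More precisely, let $\Delta(f,q)$ be the polynomial in $20+10$ variables constructed in \S\ref{s: invariant}, and let $X$ be the octic in $\bP(1,1,1,1,1,4)=\Proj\bC[y_0,\dots,y_4,w]$ given by
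\begin{equation}
\label{eq: X}
w^2=\Delta\big(f(y),q(y)\big),
\end{equation}
where $f(y)$ consists of twenty linear forms and $q(y)$ of ten quadratic forms. If the coefficients of these forms are algebraically independent over $\bQ$, then $X$ is a smooth Fano fourfold of Picard rank $1$, and it carries a class $\gamma\in\Hdg^4(X,\bZ)$ such that $3\gamma$ is algebraic and $\gamma$ is not. The same is true for a Zariski dense set of choices with rational coefficients.
\end{theorem}

\begin{remark}
\label{rem: origin}
Ottem and Rennemo~\cite{OR} constructed Fano manifolds with Brauer group $\bZ/2$ as linear sections of a singular quotient variety, of codimension large enough to miss the singularities and small enough to remain Fano. We use the same strategy, for the group $E_6$ acting on four copies of the $27$-dimensional exceptional Jordan algebra. The variables $f$, $q$ and $w$ correspond to invariants of degrees $3$, $6$ and $12$, which are familiar in supersymmetric gauge theory; see~\cite{Pouliot}. Our unramified class is modeled on the mod $3$ invariant of exceptional Jordan algebras due to Serre and Rost~\cite{Rost}, \cite[\S40]{KMRT}. We construct both the invariants and the class directly, and use no results from these sources about them. Classifying spaces of exceptional groups were used earlier by Pirutka and Yagita~\cite{PY} to produce nontorsion, nonalgebraic classes on varieties of large dimension.
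\end{remark}

\begin{remarks}
\label{rems: complements}
Let $X$ be one of the fourfolds of Theorem~\ref{thm: main}.
\begin{enumerate}
\item The cohomology of $X$ is torsion-free, so $\gamma$ has infinite order in $H^4(X,\bZ)$.
\item The products $X\times\bP^{n-4}$ are Fano counterexamples at the prime $3$ in every dimension $n\geq 4$. There are none in smaller dimension, by~\cite{Voisin06}.
\item We prove that $H^3_\nr(X,\bZ/3)\neq 0$. Hence $X$ is not stably rational, and by restriction and corestriction every dominant rational map $\bP^4\dashrightarrow X$ has degree divisible by $3$.
\end{enumerate}
\end{remarks}

\subsection*{Outline of the paper}
In~\S\ref{s: background} we collect the facts about unramified cohomology that we need. In~\S\ref{s: triples} we recall the invariant theory of triples of $3\times 3$ matrices, following Domokos and Drensky, and describe an Azumaya algebra on the quotient.

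In~\S\ref{s: invariant} we construct $\Delta$ and show that the hypersurface $W\colon w^2=\Delta$ is singular only in codimension at least $5$ (Corollary~\ref{cor: singular locus}). This is what allows smooth sections of dimension four. In~\S\ref{s: class} we write down a degree $3$ cohomology class on $W$ and prove that it is unramified on the smooth locus. In~\S\ref{s: examples} we evaluate it on a section that breaks into two copies of $\bP^4$, and deduce Theorem~\ref{thm: main} by specialization. A few matrix computations, all done by hand, are postponed to~\S\ref{s: computations}.

%****************************************************************************
\section{Unramified cohomology and Hodge theory}
\label{s: background}

Throughout, $k$ is an algebraically closed field of characteristic zero, and our constructions commute with extension of $k$. We fix a primitive cube root of unity $\zeta$ and use it to identify $\mu_3$ with $\bZ/3$ on schemes over $\bZ[1/3,\zeta]$. For such schemes, $H^i(-)$ denotes \'etale cohomology with coefficients in $\bZ/3$. A unit $c$ has a class $(c)\in H^1$, and an Azumaya algebra $\calA$ of degree $3$ has a class $[\calA]\in H^2$. For a field $F$ we have $H^2(F)=\Br(F)[3]$.

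Let $U$ be a smooth integral variety over $k$. The \defi{unramified cohomology} $H^3_\nr(U)$ is the group of classes in $H^3(k(U))$ with trivial residue at every point of codimension one. By the theorem of Bloch and Ogus~\cite{BO}, it is also the group of global sections of the Zariski sheaf associated with $V\mapsto H^3(V)$; see~\cite[\S4.1]{CT}. Thus a class $\theta\in H^3_\nr(U)$ is represented by an \'etale cohomology class in a neighborhood of each point. It can be pulled back along any morphism of smooth varieties, and it has a value $\theta(z)\in H^3(F)$ at every point $z\in U(F)$ over a field $F\supseteq k$.

\begin{theorem}[{\cite[Th\'eor\`eme~1.1]{CTV}}]
\label{thm: CTV}
Let $X$ be a smooth projective complex variety whose Chow group of zero-cycles is supported on a surface. Then $Z^4(X)$ is isomorphic to $H^3_\nr(X,\bQ/\bZ(2))$, and the latter group contains $H^3_\nr(X,\mu_n^{\otimes 2})$ as a subgroup for every $n$.
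\end{theorem}

The hypothesis holds for Fano varieties, because they are rationally connected \cite{Campana,KMM}.

\begin{lemma}
\label{lem: residues}
Let $F$ be a field over $\bZ[1/3,\zeta]$. In \textup{(1)} and \textup{(2)}, let $\nu$ be a discrete valuation on $F$ with $\nu(3)=0$, valuation ring $\calO$, residue field $\kappa$ and residue map $\partial_\nu$.
\begin{enumerate}
\item If $\beta\in H^i(\calO)$ and $c\in F^\times$, then $\partial_\nu\big(\beta_F\cup(c)\big)=\pm\nu(c)\beta_\kappa$. In particular, $\beta_\kappa\neq0$ implies $\beta_F\neq 0$.
\item Let $F'/F$ be a separable quadratic extension and $\nu'$ a valuation of $F'$ above $\nu$. If $\beta\in H^i(F)$ and $\partial_{\nu'}(\beta_{F'})=0$, then $\partial_\nu(\beta)=0$.
\item If $c\in F^\times$ is a reduced norm from a central simple $F$-algebra $A$ of degree $3$, then $[A]\cup(c)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
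The formula in (1) is standard (see~\cite[\S3.3]{CT}); for the second statement, take $c$ to be a uniformizer. In (2), $\partial_{\nu'}(\beta_{F'})$ is the restriction of $\partial_\nu(\beta)$ multiplied by the ramification index. Both the ramification index and the residue degree are prime to $3$. In (3) we may assume that $A$ is a division algebra. Then $c$ is a norm from a cubic subfield, which splits $A$, and the projection formula applies.
\end{proof}

%****************************************************************************
\section{Triples of matrices}
\label{s: triples}

Let $M=\Mat_3(k)$. We write $m^\#$ for the adjugate of $m\in M$, and
\[
m\times n:=(m+n)^\#-m^\#-n^\#.
\]
The trilinear form $\tr\big((m\times n)l\big)$ is the full polarization of the determinant, so it is symmetric. We have $1\times m=\tr(m)-m$.

The group $\Gamma:=(\SL_3\times\SL_3)/\mu_3$ acts on triples $x=(x_1,x_2,x_3)\in M^3$ by $x_i\mapsto g_1x_ig_2^{-1}$. A further copy of $\GL_3$ acts by linear substitutions among $x_1,x_2,x_3$. The ring $R:=k[M^3]^\Gamma$ contains the ten coefficients of the cubic form
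\[
f'(t):=\det(t_1x_1+t_2x_2+t_3x_3)=\sum_{i\leq j\leq l}f_{ijl}\,t_it_jt_l,
\]
as well as the sextic
\begin{equation}
\label{eq: P matrices}
P(x_1,x_2,x_3):=\tr\big((x_1^\#\times x_2^\#)\,x_3^\#\big).
\end{equation}

\begin{theorem}[{\cite{Domokos}, \cite[\S2, Theorem~1]{DD}}]
\label{thm: DD}
Up to scalars, $R$ contains unique nonzero elements $I_6$ and $I_9$ of degrees $6$ and $9$ that are invariant under substitutions from $\SL_3$. The $f_{ijl}$ and $I_6$ generate a polynomial ring $R_0$ in eleven variables, and $R=R_0\oplus R_0I_9$. For a suitable normalization, defined over $\bQ$, we have
\[
I_9^2=\delta:=I_6^3+27\,S\,I_6-\tfrac{27}{4}\,T,
\]
where $S$ and $T$ are the Aronhold invariants of $f'$.
\end{theorem}

A triple is \defi{stable} if there are no subspaces $U,U'\subset k^3$ of the same dimension $1$ or $2$ with $x_iU\subseteq U'$ for all $i$. By King's criterion~\cite{King}, this is stability in the sense of geometric invariant theory, and stable triples have trivial stabilizer in $\Gamma$. By Luna's slice theorem~\cite{Luna}, they form a principal $\Gamma$-bundle over an open subset $Y\subset\Spec R$.

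We will check identities between invariants on a three-parameter family of triples. Let $\Pi$ be the permutation matrix that sends the $j$-th basis vector to the $(j+1)$-st, with indices modulo $3$. For $z\in k^3$, the \defi{test triple} $x(z)$ is
\[
x(z):=(1,\ \Pi,\ \Pi^{-1}D),\qquad D=\diag(z_1,z_2,z_3).
\]
Let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric functions of $z$, and put $d(z)=\prod_{i<j}(z_i-z_j)$. For any triple $x$, consider the linear map between $9$-dimensional spaces
\[
K_x\colon M\to\big({\textstyle\bigwedge^2}k^3\big)^3,\qquad m\mapsto\big(x_im-(x_im)^t\big)_{i=1,2,3},
\]
and the nine matrices
\begin{equation}
\label{eq: nine}
x_i,\qquad x_j^\#\times x_l^\#,\qquad x_i^\#\times(x_j\times x_l),\qquad\text{where }\{i,j,l\}=\{1,2,3\}.
\end{equation}
Finally, let $\tau$ be the involution $x\mapsto(x_1^t,x_2^t,x_3^t)$. It normalizes $\Gamma$, so it acts on $R$ and on $Y$.

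\begin{lemma}
\label{lem: test}
For the test triple $x=x(z)$:
\begin{enumerate}
\item $f'=t_1^3+t_2^3+\sigma_3t_3^3-\sigma_1t_1t_2t_3$ and $P=-\sigma_2$.
\item $K_x$ is invertible if and only if $d(z)\neq0$.
\item $\tau(x)$ is in the $\Gamma$-orbit of $x(z')$, where $z'$ is an odd permutation of $z$.
\item The matrices~\eqref{eq: nine} have determinant $\pm d(z)^3$ with respect to the standard basis of $M$.
\end{enumerate}
\end{lemma}

We prove this lemma in~\S\ref{s: computations}.

\begin{proposition}
\label{prop: triples}
\hfill
\begin{enumerate}
\item The polynomial $\det K_x$ is a nonzero multiple of $I_9(x)$, and $I_9(x(z))$ is a nonzero multiple of $d(z)$.
\item The involution $\tau$ acts trivially on $R_0$, and $\tau^*I_9=-I_9$.
\item The polynomial $\delta\in R_0$ is irreducible.
\item If $I_9(x)\neq0$, or if $f'$ is irreducible, then $x$ is stable.
\item The orbits of the test triples under $\Gamma\times\GL_3$ cover a dense subset of $M^3$.
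\end{enumerate}
\end{proposition}

\begin{proof}
The map $K_x$ is equivariant if $m$ transforms as $g_2mg_1^t$. Hence $\det K_x$ is an invariant of $\Gamma\times\SL_3$ of degree $9$, and it is nonzero by Lemma~\ref{lem: test}(2). It has degree $3$ in $x_3$, so its value at $x(z)$ is a cubic form in $z$ with the same zeros as $d(z)$. This proves (1).

The involution $\tau$ fixes $f'$. By uniqueness it multiplies $I_6$ and $I_9$ by signs, and the relation $I_9^2=\delta$ shows that it fixes $I_6$. The sign for $I_9$ follows from (1) and Lemma~\ref{lem: test}(3). This proves (2).

If the monic cubic $\delta$ in $I_6$ were reducible, it would have a root in $k[f_{ijl}]$, homogeneous of degree $2$. This root would be fixed by the connected group $\SL_3$. Ternary cubics have no nonzero invariant of degree $2$, and $0$ is not a root because $T\neq0$. This proves (3).

Suppose that $x_iU\subseteq U'$ for all $i$, with $\dim U=\dim U'\in\{1,2\}$. Then $f'$ is a block triangular determinant, so it is not irreducible. Moreover, $K_x$ maps the subspace $U\otimes U'\subset M$, of dimension $1$ or $4$, into $(\bigwedge^2U')^3$, of dimension $0$ or $3$. Hence $I_9(x)=0$. This proves (4).

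By Lemma~\ref{lem: test}(1), $P$ is not a polynomial in the $f_{ijl}$. As it has degree $6$, it follows that $R_0=k[f_{ijl},P]$. For a general triple $x$ the cubic $f'$ is smooth, and after a substitution it has the Hesse form $t_1^3+t_2^3+t_3^3-\sigma t_1t_2t_3$. Choose $z$ with $(\sigma_1,\sigma_2,\sigma_3)=(\sigma,-P(x),1)$. Then $x$ and $x(z)$ have the same image in $\Spec R_0$, and after permuting the $z_i$ they have the same image in $\Spec R$. Both are stable, so they lie in the same $\Gamma$-orbit. This proves (5).
\end{proof}

The two projections $\Gamma\to\PGL_3$ define Azumaya algebras $\calA_1$ and $\calA_2$ of degree $3$ on $Y$. We put $\calA:=\calA_2$. Its sections are the matrix-valued functions of $x$ that transform by conjugation with $g_2$.

\begin{lemma}
\label{lem: opposite}
We have $\tau^*[\calA]=-[\calA]$ in $\Br(Y)$. The generic point $\eta$ of the divisor $\{I_9=0\}\subset\Spec R$ lies in $Y$, and the fiber of $\calA$ at $\eta$ is split.
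\end{lemma}

\begin{proof}
The representation $m\mapsto g_1mg_2^{-1}$ of $\Gamma$ gives an invertible $(\calA_1,\calA_2)$-bimodule, so the two algebras have the same Brauer class. Transposition exchanges the two factors of $\Gamma$ and reverses products, so $\tau^*\calA_2\simeq\calA_1^{\mathrm{op}}$. This gives the first claim.

We have $R/(I_9)=R_0/(\delta)$, which is a domain and is finite over $k[f_{ijl}]$. At $\eta$ the form $f'$ is therefore the generic ternary cubic, and $\eta\in Y$ by Proposition~\ref{prop: triples}(4). Since $\tau$ acts trivially on $R_0/(\delta)$, the class of $\calA$ at $\eta$ equals its own negative. It is also killed by $3$, so it is zero.
\end{proof}

%****************************************************************************
\section{An invariant of weight eight}
\label{s: invariant}

%%%%%%%%%%%%%%%%%%%%%%
\subsection{The exceptional cubic form}
\label{ss: cubic form}

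Let $J=M\oplus M\oplus M$, with the cubic form and the symmetric pairing
\begin{align*}
N(a,b,c)&=\det a+\det b+\det c-\tr(abc),\\
\big\langle(a,b,c),(a',b',c')\big\rangle&=\tr(aa'+bc'+cb').
\end{align*}
The gradient of $N$ with respect to this pairing is
\[
(a,b,c)^\#=(a^\#-bc,\ c^\#-ab,\ b^\#-ca),
\]
and we define $\times$ by polarizing $\#$ as before. We identify $M$ with the first summand of $J$; on it, $\#$ and $\times$ are the operations of~\S\ref{s: triples}. This is the split exceptional Jordan algebra, presented as a first Tits construction, and it satisfies $x^{\#\#}=N(x)x$ \cite[\S\S38--39]{KMRT}. Differentiating this identity gives
\begin{equation}
\label{eq: adjoint}
x^\#\times(x\times x')=N(x)\,x'+\langle x^\#,x'\rangle\,x.
\end{equation}

Let $G\subset\GL(J)$ be the group preserving $N$. It is connected of type $E_6$, and it is stable under taking the inverse adjoint $g\mapsto\tilde g$ with respect to the pairing \cite[\S7.3]{SV}. Since $(gx)^\#=\tilde g\,x^\#$, the symmetric function
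\[
P(x_1,x_2,x_3):=\big\langle x_1^\#\times x_2^\#,\ x_3^\#\big\rangle
\]
on $J^3$ is $G$-invariant. It extends~\eqref{eq: P matrices}. The group $G$ contains the transformations
\[
(a,b,c)\mapsto(g_1ag_2^{-1},\ g_2bg_3^{-1},\ g_3cg_1^{-1}),\qquad g_1,g_2,g_3\in\SL_3,
\]
the cyclic permutations of $(a,b,c)$, and the involution $\tau(a,b,c)=(a^t,c^t,b^t)$.

Let $\Omega\subset M^3$ be the open set where $I_9\neq0$. We regard $\Omega\times J$ as a subvariety of $J^4$.

\begin{lemma}
\label{lem: slice}
The action map $G\times(\Omega\times J)\to J^4$ is smooth.
\end{lemma}

\begin{proof}
It suffices to show that $\Lie(G)\cdot x+M^3=J^3$ for $x\in\Omega$. Let $U_i$ be the standard representation of the $i$-th copy of $\SL_3$, so that
\[
J=\Hom(U_2,U_1)\oplus\Hom(U_3,U_2)\oplus\Hom(U_1,U_3).
\]
As a representation of $\SL_3^3$, the Lie algebra of $G$ is the sum of $\mathfrak{sl}_3^3$, of $\mathfrak g_1=U_1\otimes U_2\otimes U_3$, and of the dual of $\mathfrak g_1$; see~\cite[Chapter~13]{Adams}. By Schur's lemma, $\mathfrak g_1$ sends the first summand of $J$ to the third, by a multiple of the map
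\[
(u_1\otimes u_2\otimes u_3)\otimes a\mapsto(au_2\wedge u_1)\otimes u_3\in{\textstyle\bigwedge^2}U_1\otimes U_3=\Hom(U_1,U_3).
\]
The multiple is nonzero, since otherwise cyclic symmetry would force $\mathfrak g_1$ to act trivially on all of $J$. Up to this scalar, the map $\mathfrak g_1\to\Hom(U_1,U_3)^3$ given by acting on $x$ is $K_x\otimes\mathrm{id}_{U_3}$. It is bijective by Proposition~\ref{prop: triples}(1). Thus $\Lie(G)\cdot x$ contains all triples from the third summand. Applying this to $\tau(x)\in\Omega$ and conjugating by $\tau$, we see that it also contains all triples from the second.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\subsection{Thirty invariants}

We view $x=(x_1,\dots,x_4)\in J^4$ as the linear map $k^4\to J$ that sends the basis vector $\varepsilon_i$ to $x_i$. The resulting action of $\GL_4$ commutes with that of $G$. The twenty coefficients of
\[
f(t):=N(t_1x_1+\dots+t_4x_4)=\sum_{i\leq j\leq l}f_{ijl}\,t_it_jt_l
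\]
are $G$-invariant. Let $\calD\subset k[J^4]^G$ be the $\GL_4$-submodule spanned by the products of two of them.

\begin{lemma}
\label{lem: q}
There is a $\GL_4$-equivariant linear map $q\colon\mathrm{Sym}^2(\bigwedge^3k^4)\to k[J^4]^G$, defined over $\bQ$, such that for all $v_1,v_2,v_3\in k^4$ we have
\begin{equation}
\label{eq: q}
q\big((v_1\wedge v_2\wedge v_3)^2\big)\equiv P\big(x(v_1),x(v_2),x(v_3)\big)\pmod{\calD}.
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq: adjoint}, the derivative of $P(x_1,x_2+sx_1,x_3)$ at $s=0$ is
\[
\big\langle x_1^\#\times(x_1\times x_2),x_3^\#\big\rangle=N(x_1)\langle x_2,x_3^\#\rangle+\langle x_1^\#,x_2\rangle\langle x_1,x_3^\#\rangle,
\]
which lies in $\calD$. The same holds after permuting $x_1,x_2,x_3$, and $P(x_1,x_2,x_3)$ does not involve $x_4$. By Lemma~\ref{lem: test}(1), $P(x_1,x_2,x_3)$ is not in $\calD$. Its image in $k[J^4]^G/\calD$ is therefore a highest weight vector of weight $(2,2,2,0)$. It generates a copy of the irreducible representation $\mathrm{Sym}^2(\bigwedge^3k^4)$, which lifts to $k[J^4]^G$ by complete reducibility. The whole argument can be carried out over $\bQ$.
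\end{proof}

Let $\xi_i\in\bigwedge^3k^4$ be the product of the basis vectors other than $\varepsilon_i$, in increasing order, and put $q_{ij}=q(\xi_i\xi_j)$. We obtain a morphism
\[
\Phi=(f,q)\colon J^4\to\bA:=\bA^{20}\times\bA^{10}.
\]
It is $G$-invariant, and equivariant for a linear action of $\GL_4$ on $\bA$. We give the coordinates $f_{ijl}$ \defi{weight} $1$ and the coordinates $q_{ij}$ weight $2$; the weight is one third of the degree in $x$. Sorting the coordinates by their degree in $x_4$ gives the following table, in which $i,j,l\leq3$.
\[
\begin{array}{c|c|c|c|c}
\text{degree in }x_4&0&1&2&3\\
\hline
\text{coordinates}&f_{ijl},\ q_{44}&f_{ij4},\ q_{i4}&f_{i44},\ q_{ij}&f_{444}\\
\hline
\text{number}&10+1&6+3&3+6&1
\end{array}
\]
The restriction of $q_{44}$ to $M^3$ is a nonzero invariant of $\Gamma\times\SL_3$ of degree $6$, so it is a nonzero multiple of $I_6$. We may therefore identify the ring generated by the first eleven coordinates with $R_0$. In this way $\delta$ becomes a polynomial on $\bA$. Let $\bA^\circ\subset\bA$ be the open set where $\delta\neq0$.

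For later use we note that
\begin{equation}
\label{eq: q44}
q_{44}(x(z))=-\sigma_2+\tfrac1{12}\sigma_1^2.
\end{equation}
Indeed, $q_{44}-P$ is an element of $\calD$ of multidegree $(2,2,2,0)$, so Lemma~\ref{lem: test}(1) gives $q_{44}(x(z))=-\sigma_2+c\,\sigma_1^2$ for a constant $c$. Now $\delta(x(z))$ is a nonzero multiple of $d(z)^2=-4\sigma_2^3+\sigma_1^2\sigma_2^2+\cdots$, where the omitted terms have degree at most $1$ in $\sigma_2$. Since $\delta$ has no term in $I_6^2$, we get $c=1/12$.

Now restrict $\Phi$ to $M^3\times J$. Write $x$ for the triple $(x_1,x_2,x_3)$, and put
\[
x_4=(a,b,c),\qquad e=bc,\qquad u=\det b,\qquad v=\det c.
\]
The coordinates of $\Phi$ are invariant under $g_3\in\SL_3$. By the first fundamental theorem of invariant theory they are polynomials in $x$, $a$, $e$, $u$ and $v$. The coordinates of degrees $1$, $2$ and $3$ in $x_4$ thus take the form
\begin{equation}
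\label{eq: triangular}
\lambda_x(a),\qquad\mu_x(e)+\rho_x(a),\qquad u+v+\det a-\tr(ae),
\end{equation}
where $\lambda_x,\mu_x\colon M\to k^9$ are linear and $\rho_x\colon M\to k^9$ is quadratic, all depending polynomially on $x$.

\begin{proposition}
\label{prop: linear maps}
For $x\in\Omega$, the maps $\lambda_x$ and $\mu_x$ are invertible.
\end{proposition}

\begin{proof}
We compute $\mu_x$ by setting $a=0$. Then $f_{ij4}=0$ and $f_{i44}=-\tr(x_ie)$ for $i,j\leq3$. For $m,n\in M$ we have
\[
P(m,n,x_4)=-\tr\big((m^\#\times n^\#)\,e\big).
\]
Apply~\eqref{eq: q} to the vectors $(\varepsilon_j,\varepsilon_l,\varepsilon_4)$, and to $(\varepsilon_i,\varepsilon_j+s\varepsilon_l,\varepsilon_4)$, taking the coefficient of $s$ in the latter case. We find that the nine components of $\mu_x(e)$ are the traces of $e$ against the nine matrices~\eqref{eq: nine}, up to nonzero constants and up to adding combinations of the $\tr(x_ie)$ to the other six. By Lemma~\ref{lem: test}(4), $\det\mu_{x(z)}$ is a nonzero multiple of $d(z)^3$.

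The polynomial $\det\mu_x$ is invariant under $\Gamma\times\SL_3$ and homogeneous of degree $3\cdot1+6\cdot4=27$. So is $I_9^3$. The two are proportional on the test triples, and hence everywhere, by Proposition~\ref{prop: triples}(5). Thus $\mu_x$ is invertible for $x\in\Omega$. It follows that, if $\Lambda\subset M$ denotes the span of $x_1,x_2,x_3$, then
\begin{equation}
\label{eq: span}
\Lambda\text{ and the matrices }m^\#\times n^\#\ (m,n\in\Lambda)\text{ span }M.
\end{equation}

Suppose now that $x\in\Omega$ and $\lambda_x(a)=0$. The vanishing of the $f_{ij4}$ says that $\tr(m^\#a)=0$ for $m\in\Lambda$. Polarizing, we get
\[
\tr\big(m\,(l\times a)\big)=0\qquad\text{for }l,m\in\Lambda.
\]
Next apply~\eqref{eq: q} to $(v_1,v_2,v_3+\varepsilon_4)$, with $v_1,v_2,v_3$ in the span of $\varepsilon_1,\varepsilon_2,\varepsilon_3$, and take the part of degree $1$ in $x_4$. Since the $q_{i4}$ and $f_{ij4}$ vanish, we get
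\[
\tr\big((m^\#\times n^\#)(l\times a)\big)=0\qquad\text{for }l,m,n\in\Lambda.
\]
By~\eqref{eq: span}, $l\times a=0$ for all $l\in\Lambda$. If $f'\neq0$, we can take $l$ invertible. Then $1\times(l^{-1}a)=0$, that is, $l^{-1}a=\tr(l^{-1}a)\cdot1$, which forces $a=0$.

We have shown that the zeros of $\det\lambda_x$ on $\Omega$ lie in the locus $f'=0$. This locus has codimension at least $2$, so there are no zeros.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\subsection{The branch divisor}

Let $E=\Omega\times M\times M\times\bA^1$, with coordinates $(x,a,e,s)$. The group $\widehat\Gamma=\Gamma\rtimes\langle\tau\rangle$ acts on $E$: an element of $\Gamma$ sends $a$ to $g_1ag_2^{-1}$ and $e$ to $g_2eg_1^{-1}$, the involution $\tau$ transposes all the matrices, and $s$ is fixed. Replacing $u+v$ by $s$ in~\eqref{eq: triangular}, we obtain a $\widehat\Gamma$-invariant morphism $\Psi\colon E\to\bA^\circ$ such that
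\begin{equation}
\label{eq: factorization}
\Phi\big(x,(a,b,c)\big)=\Psi(x,\ a,\ bc,\ \det b+\det c).
\end{equation}

\begin{corollary}
\label{cor: bundle}
The morphism $\Psi\colon E\to\bA^\circ$ is a principal $\widehat\Gamma$-bundle.
\end{corollary}

\begin{proof}
By parts (2) and (4) of Proposition~\ref{prop: triples}, $\Omega\to\Spec R_0[1/\delta]$ is a principal $\widehat\Gamma$-bundle. By Proposition~\ref{prop: linear maps}, the expressions~\eqref{eq: triangular} can be solved successively for $a$, $e$ and $s$. Hence $E$ is the pullback of this bundle to $\bA^\circ$.
\end{proof}

The invariant function $s^2-4\det e$ on $E$ therefore descends to a regular function $\Delta^\circ$ on $\bA^\circ$, defined over $\bQ$. We set
\[
\Delta:=\delta\cdot\Delta^\circ,\qquad\text{so that}\qquad\Delta\big(\Phi(x,(a,b,c))\big)=I_9(x)^2\,(\det b-\det c)^2.
\]

\begin{theorem}
\label{thm: Delta}
The function $\Delta$ is an irreducible polynomial on $\bA$. It is homogeneous of weight $8$ and invariant under $\SL_4$.
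\end{theorem}

\begin{proof}
The function $\Delta^\circ$ generates a prime ideal of $k[\bA^\circ]$, because its pullback to $E$ does. By~\eqref{eq: triangular} it is monic of degree $2$ in $f_{444}$. Let $n\geq0$ be minimal such that $\Delta_1=\delta^n\Delta^\circ$ is a polynomial. Then $\Delta_1$ is not divisible by the irreducible polynomial $\delta$, so $\Delta_1$ is irreducible. We show first that the hypersurface $\{\Delta_1=0\}$ is stable under $\GL_4$, by identifying it with a set of critical values of $\Phi$.

By Lemma~\ref{lem: slice} and $G$-invariance, $\Phi$ is a submersion at a point of $\Omega\times J$ if and only if its restriction to $\Omega\times J$ is. This restriction factors as in~\eqref{eq: factorization}, through a map $\Omega\times J\to E$ that is equivariant for $\SL_3\times\SL_3$. The image of the differential of this map therefore contains the tangent space to the fiber of $\Psi$. It follows that $\Phi$ is a submersion exactly where
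\[
(b,c)\mapsto(e,s)=(bc,\ \det b+\det c)
\]
is one. Where $u=\det b\neq0$ we can use $(b,e)$ as coordinates. Then $s=u+\det(e)/u$, and its differential at fixed $e$ is $(1-v/u)\,du$. So the critical points with $u\neq0$ are those with $u=v$.

Let $O\subset J^4$ be the union of the $G$-translates of $\{u\neq0\}\subset\Omega\times J$. It is open by Lemma~\ref{lem: slice}. The critical locus of $\Phi$ meets $O$ in the union of the $G$-translates of $\{u=v\neq0\}$, which is irreducible. The closure of this set is thus an irreducible component of the critical locus. The connected group $\GL_4$ preserves the critical locus, so it preserves this component and the closure of its image. That closure is $\{\Delta_1=0\}$.

Hence $\GL_4$ acts on $\Delta_1$ through a power of the determinant. In particular, $\Delta_1$ has the same degree in each of $x_1,\dots,x_4$. The multidegree of $\delta$ is $(6,6,6,0)$, and that of $\Delta^\circ$ is $(0,0,0,6)$. Therefore $n=1$ and $\Delta=\Delta_1$. Its total degree is $24$, so its weight is $8$.
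\end{proof}

\begin{corollary}
\label{cor: singular locus}
The singular locus of the hypersurface $\{\Delta=0\}$ has codimension at least $5$ in $\bA$.
\end{corollary}

\begin{proof}
The hypersurface $s^2=4\det e$ in $\bA^{10}$ is singular where $s=0$ and $e$ has rank at most $1$. This locus has dimension $5$. By Corollary~\ref{cor: bundle} the claim holds on $\bA^\circ$, and by Theorem~\ref{thm: Delta} it holds on every $\GL_4$-translate of $\bA^\circ$.

Suppose that $(f,q)$ lies in none of these translates. Since $\delta$ is a cubic in $q_{44}$ with constant leading coefficient, for each independent triple $v_1,v_2,v_3\in k^4$ the number $q((v_1\wedge v_2\wedge v_3)^2)$ is one of at most three values determined by $f$ and the $v_i$. Ten suitable such numbers determine $q$. So there are finitely many $q$ for each $f$, and the complement of the translates has codimension at least $10$.
\end{proof}

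%****************************************************************************
\section{An unramified class}
\label{s: class}

Let $W\subset\bA\times\bA^1$ be the hypersurface $w^2=\Delta$. It is integral, and normal by Corollary~\ref{cor: singular locus}. The group $\bG_m$ acts on it by
\[
t\cdot(f,q,w)=(tf,\ t^2q,\ t^4w).
\]
Let $W^\circ\subset W$ be the open set where $\delta\neq0$, and let
\[
\widetilde E=\{(x,a,e,u,v)\in\Omega\times M\times M\times\bA^2:uv=\det e\}.
\]
The formulas
\[
s=u+v,\qquad w=I_9(x)\,(u-v)
\]
identify $\widetilde E$ with $E\times_{\bA^\circ}W^\circ$. Thus $\widetilde E\to W^\circ$ is a principal $\widehat\Gamma$-bundle, where $\Gamma$ fixes $u$ and $v$ and $\tau$ exchanges them. The quotient
\[
\widetilde W:=\widetilde E/\Gamma
\]
is the connected \'etale double cover of $W^\circ$ obtained by adjoining $I_9=\sqrt\delta$, with covering involution $\tau$. It maps to $Y$, and we write $\calA$ also for the pullback of the Azumaya algebra of~\S\ref{s: triples}. The functions $u$ and $v$ are regular on $\widetilde W$. Define
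\begin{equation}
\label{eq: theta}
\tilde\theta:=[\calA]\cup\big(u/f_{111}\big)\in H^3\big(k(\widetilde W)\big).
\end{equation}

The matrices $x_1^{-1}x_2$ and $ex_1$ transform by conjugation with $g_2$, so they are rational sections of $\calA$. Their reduced norms are $f_{222}/f_{111}$ and $uvf_{111}$. The latter equals $uv/f_{111}^2$ up to a cube. Lemma~\ref{lem: residues}(3) now gives two more representatives:
\begin{equation}
\label{eq: representatives}
\tilde\theta=[\calA]\cup\big(u/f_{222}\big)=-[\calA]\cup\big(v/f_{111}\big).
\end{equation}
By Lemma~\ref{lem: opposite}, the last expression is $\tau^*\tilde\theta$. So $\tilde\theta$ is $\tau$-invariant. Since $2$ is prime to $3$, it is the restriction of a unique class
\[
\theta\in H^3\big(k(W)\big).
\]

\begin{proposition}
\label{prop: unramified}
The class $\theta$ lies in $H^3_\nr(W^\sm)$, where $W^\sm$ is the smooth locus of $W$.
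\end{proposition}

\begin{proof}
Let $\nu$ be a discrete valuation of $k(\widetilde W)$ lying above a prime divisor of $W$. By Lemma~\ref{lem: residues}(2), it suffices to show that $\partial_\nu\tilde\theta=0$.

Suppose first that $\nu(\delta)=0$. Then $\nu$ is the valuation of a prime divisor of $\widetilde W$, and $\calA$ is an Azumaya algebra there. The locus $u=v=0$ has codimension $2$ in $\widetilde E$, and hence in $\widetilde W$. Since $\tilde\theta$ is $\tau$-invariant, we may assume that $\nu(u)=0$. The locus $f_{111}=f_{222}=0$ also has codimension $2$, because $W$ is finite over $\bA$. So one of $u/f_{111}$ and $u/f_{222}$ is a unit at $\nu$. The residue vanishes by~\eqref{eq: theta}, \eqref{eq: representatives} and Lemma~\ref{lem: residues}(1).

Suppose now that $\nu(\delta)>0$. As $W$ is finite over $\bA$, our prime divisor dominates $\{\delta=0\}\subset\bA$. The valuation ring of $\nu$ contains $R_0$ and $I_9$, and the center of $\nu$ on $\Spec R$ is the generic point $\eta$ of $\{I_9=0\}$. By Lemma~\ref{lem: opposite}, $\calA$ extends to an Azumaya algebra over the valuation ring, and it splits over the residue field. Lemma~\ref{lem: residues}(1) shows that $\partial_\nu\tilde\theta=0$, whatever the value of $\nu(u/f_{111})$.
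\end{proof}

\begin{lemma}
\label{lem: scaling}
For every field $F\supseteq k$, every $z\in W^\sm(F)$ and every $t\in F^\times$, we have $\theta(t\cdot z)=\theta(z)$.
\end{lemma}

\begin{proof}
We must show that the pullbacks of $\theta$ to $\bG_m\times W^\sm$ by the action and by the projection agree. This can be checked over the function field, and after a quadratic extension. Put $g_t=\diag(t,1,1)$, and let $\bG_m$ act on $\widetilde E$ by
\[
t\cdot(x,a,e,u,v)=(g_tx,\ g_ta,\ t\,eg_t^{-1},\ tu,\ tv).
\]
This is the effect of multiplying $x_1,\dots,x_4$ by a cube root $t^{1/3}$ and then applying $(t^{-1/3}g_t,1)\in\Gamma$, so it lifts the action on $W^\circ$. It normalizes $\Gamma$ and does not change the component $g_2$. It therefore induces an action on $\widetilde W$ for which $\calA$ is equivariant. The function $u/f_{111}$ is invariant, so the two pullbacks of $\tilde\theta$ agree.
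\end{proof}

%****************************************************************************
\section{Examples}
\label{s: examples}

Let $\calP\simeq\bA^{250}$ be the space of maps
\[
\phi\colon\bA^5\to\bA,\qquad y\mapsto\big(f(y),q(y)\big),
\]
with $f(y)$ linear and $q(y)$ quadratic in $y=(y_0,\dots,y_4)$. For $\phi\in\calP$, the polynomial $\Delta\circ\phi$ is a form of degree $8$. We write $X_\phi$ for the hypersurface~\eqref{eq: X}.

%%%%%%%%%%%%%%%%%%%%%%
\subsection{Smooth sections}

Let $\calP^\sm\subset\calP$ be the open set, defined over $\bQ$, where $\Delta\circ\phi$ defines a smooth octic in $\bP^4$.

\begin{lemma}
\label{lem: smooth}
The set $\calP^\sm$ is nonempty.
\end{lemma}

\begin{proof}
For fixed $y\neq0$, the map $\phi\mapsto\phi(y)$ is linear and surjective. So the evaluation map $\calP\times(\bA^5\setminus\{0\})\to\bA$ is smooth. By Corollary~\ref{cor: singular locus}, the singular locus of the universal octic has codimension at least $5$ in $\calP\times\bP^4$. It therefore does not dominate $\calP$, and the claim follows from generic smoothness.
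\end{proof}

Let $\phi\in\calP^\sm(k)$, so that $X_\phi$ is smooth. By the chain rule, $\phi(y)$ is not a singular point of $\{\Delta=0\}$ for any $y\neq0$. Hence we have morphisms
\[
X_\phi\setminus\{y_i=0\}\to W^\sm,\qquad(y,w)\mapsto\big(\phi(y/y_i),\ w/y_i^4\big).
\]
On overlaps they differ by the action of $\bG_m$. By Proposition~\ref{prop: unramified} and Lemma~\ref{lem: scaling}, the pullbacks of $\theta$ glue to a class
\[
\theta_\phi\in H^3_\nr(X_\phi).
\]

%%%%%%%%%%%%%%%%%%%%%%
\subsection{A reducible section}

Let $\phi_0\in\calP(\bQ)$ be given by
\[
f=y_1t_1^3+y_2t_2^3+y_3t_3^3+y_4t_4^3-3y_0t_1t_2t_3,\qquad q_{44}=-\tfrac94\,y_0^2,
\]
with all the other $q_{ij}$ equal to zero. We work in the chart $y_1=1$, and put
\[
F=k(y_0,y_2,y_3,y_4),\qquad r=y_2y_3-y_0^3.
\]

\begin{proposition}
\label{prop: special point}
There is a point $z_0\in W^\sm(F)$ above $\phi_0(y_0,1,y_2,y_3,y_4)\in\bA(F)$ such that $w(z_0)\neq0$ and
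\[
\theta(z_0)=\pm(r)\cup(y_2)\cup(y_4).
\]
\end{proposition}

\begin{proof}
Let $A$ be the cyclic $F$-algebra generated by $\mathbf i$ and $\mathbf j$, with
\[
\mathbf i^3=r,\qquad\mathbf j^3=y_2,\qquad\mathbf{ji}=\zeta\,\mathbf{ij},
\]
and consider the triple $x=\big(1,\ \mathbf j,\ \mathbf j^{-1}(y_0+\mathbf i)\big)\in A^3$. Over an algebraic closure $\overline F$, we identify $A$ with a matrix algebra by
\[
\mathbf i\mapsto r^{1/3}\diag(\zeta^{-1},\zeta^{-2},1),\qquad\mathbf j\mapsto y_2^{1/3}\,\Pi.
\]
Then $x$ is obtained from the test triple with $D=y_0+\mathbf i$ by the substitution $\diag(1,y_2^{1/3},y_2^{-1/3})\in\SL_3$. For this test triple,
\[
\sigma_1=3y_0,\qquad\sigma_2=3y_0^2,\qquad\sigma_3=y_0^3+r=y_2y_3,
\]
and $d(z)$ is a nonzero constant times $r$. By Lemma~\ref{lem: test}(1), Proposition~\ref{prop: triples}(1) and~\eqref{eq: q44}, the invariants of $x$ are
\[
f'=t_1^3+y_2t_2^3+y_3t_3^3-3y_0t_1t_2t_3,\qquad q_{44}=-\tfrac94\,y_0^2,\qquad I_9=c\,r,
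\]
with $c\in k^\times$.

Consider the point $(x,a,e,u,v)=(x,0,0,y_4,0)$ of $\widetilde E(\overline F)$. Its Galois conjugates are obtained from it by the cocycle defining $A$, which takes values in the diagonal subgroup $\PGL_3\subset\Gamma$. So its image $\tilde z_0$ in $\widetilde W$ is an $F$-point, at which $\calA$ has class $\pm(r)\cup(y_2)$. The function $u/f_{111}$ is a unit near $\tilde z_0$, with value $y_4$. Hence $\tilde\theta(\tilde z_0)=\pm(r)\cup(y_2)\cup(y_4)$.

Let $z_0$ be the image of $\tilde z_0$ in $W$. Since $a=e=0$, formula~\eqref{eq: triangular} shows that its coordinates of degrees $1$ and $2$ in $x_4$ vanish, and that $f_{444}=y_4$. So $z_0$ lies above the required point of $\bA$. Finally, $w(z_0)=c\,ry_4\neq0$, so $W$ is smooth at $z_0$.
\end{proof}

\begin{remark}
The proof shows that $X_{\phi_0}$ is the union of the two copies of $\bP^4$ given by $w=\pm c\,y_4(y_1y_2y_3-y_0^3)$.
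\end{remark}

%%%%%%%%%%%%%%%%%%%%%%
\subsection{Specialization}

As in~\cite{Schreieder19}, we show that a class is nonzero by computing it on one component of a degeneration. We degenerate to characteristic $p$, in order to obtain examples over $\bQ$.

\begin{proposition}
\label{prop: specialization}
The following holds for all but finitely many primes $p$. Let $\phi\in\calP(\bZ_p)$ be congruent to $\phi_0$ modulo $p$, and suppose that $\phi\in\calP^\sm(\bQ_p)$. Then the class $\theta_\phi$ on the fourfold $X_\phi$ over $\Qbar_p$ is nonzero.
\end{proposition}

\begin{proof}
Take $k=\Qbar$ in Proposition~\ref{prop: special point}. Choose an affine open set $U\subset W$ containing the image of $z_0$, on which $w$ is invertible and $\theta$ is represented by a class $\vartheta\in H^3(U)$. The point $z_0$ extends to a morphism $V\to U$, where $V\subset\bA^4$ is a dense affine open set. After shrinking $V$, the functions $r$, $y_2$ and $y_4$ are units on $V$, and
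\begin{equation}
\label{eq: spread}
\vartheta|_V=\pm(r)\cup(y_2)\cup(y_4)\quad\text{in }H^3(V).
\end{equation}
\'Etale cohomology commutes with filtered colimits of rings. Hence there are a number field $k_0\ni\zeta$ and an integer $n$ divisible by $6$ such that the polynomial $\Delta$, the open sets $U\subset W$ and $V\subset\bA^4$, the morphism $V\to U$ above $\phi_0$, the class $\vartheta$ and the identity~\eqref{eq: spread} all extend over $\calO_{k_0}[1/n]$. We keep the same letters for these models. Enlarging $n$, we may assume that $w$ is a unit on $U$ and that every fiber of $V$ is nonempty.

Let $p\nmid n$, fix an embedding $\Qbar\subset\Qbar_p$, and let $\phi$ be as in the statement. Let $L\subset\Qbar_p$ be any finite extension of $\bQ_p$ containing $k_0$, with ring of integers $\calO_L$ and residue field $\bF$. Consider the affine $\calO_L$-scheme
\[
\calX\colon\quad w^2=\Delta\big(\phi(y_0,1,y_2,y_3,y_4)\big),
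\]
with its morphisms to $W$ and to $\bA^4_{\calO_L}$. Since $\phi\equiv\phi_0\bmod p$, the reduction of $V\to U$ defines a point of $\calX$ above the generic point of $\bA^4_\bF$, with residue field $\kappa=\bF(y_0,y_2,y_3,y_4)$. This point maps into $U$, so $2w$ is a unit there and $\calX\to\bA^4_{\calO_L}$ is \'etale. Its local ring $\calO$ is therefore a discrete valuation ring, with fraction field $L(X_\phi)$ and residue field $\kappa$.

The morphism $\Spec\calO\to W$ factors through $U$. Let $\beta\in H^3(\calO)$ be the pullback of $\vartheta$. By~\eqref{eq: spread}, $\beta_\kappa=\pm(r)\cup(y_2)\cup(y_4)$. The field $\kappa$ is purely transcendental over $\bF$ on $y_0$, $r$, $y_2$ and $y_4$, so three successive residues show that $\beta_\kappa\neq0$. By Lemma~\ref{lem: residues}(1), $\beta$ has nonzero image in $H^3(L(X_\phi))$.

This holds for every $L$, so the image of $\beta$ in the direct limit $H^3(\Qbar_p(X_\phi))$ is nonzero. That image is $\theta_\phi$.
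\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\subsection{Proof of Theorem~\ref{thm: main}}

Fix a prime $p$ for which Proposition~\ref{prop: specialization} holds, and let $B\subset\calP(\bZ_p)$ be the set of points congruent to $\phi_0$ modulo $p$.

The rational points of $B$ are Zariski dense in $\calP$. By Lemma~\ref{lem: smooth}, so are those that lie in $\calP^\sm$. For such a point $\phi$, we transport $\theta_\phi$ along a field isomorphism $\Qbar_p\simeq\bC$, and find that $H^3_\nr(X_{\phi,\bC},\bZ/3)\neq0$.

The set $B$ also contains a point whose coordinates are algebraically independent over $\bQ$, and this point lies in $\calP^\sm$. Every $\phi\in\calP(\bC)$ with algebraically independent coordinates is its image under some isomorphism $\Qbar_p\simeq\bC$. So $X_\phi$ is smooth and $H^3_\nr(X_\phi,\bZ/3)\neq0$ in this case too.

In both cases $X=X_\phi$ is a double cover of $\bP^4$ branched along a smooth octic. Its anticanonical bundle is the pullback of $\calO_{\bP^4}(1)$, so $X$ is Fano. By the Lefschetz theorem for weighted hypersurfaces that avoid the singularities of the ambient space \cite[Appendix~B]{Dimca}, $X$ has Picard rank $1$ and torsion-free cohomology. By Theorem~\ref{thm: CTV}, the group $Z^4(X)$ contains an element of order $3$. We take $\gamma$ to be any Hodge class representing it.
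\qed

%****************************************************************************
\section{Computations}
\label{s: computations}

It remains to prove Lemma~\ref{lem: test}. Recall that $x_1=1$, $x_2=\Pi$ and $x_3=\Pi^{-1}D$, and that indices are taken modulo $3$. The adjugates are
\[
x_1^\#=1,\qquad x_2^\#=\Pi^{-1},\qquad x_3^\#=D^\#\Pi.
\]

\medskip
\noindent{\bf Step 1: The invariants.} We have
\[
f'=\det\begin{pmatrix}t_1&z_2t_3&t_2\\t_2&t_1&z_3t_3\\z_1t_3&t_2&t_1\end{pmatrix}=t_1^3+t_2^3+\sigma_3t_3^3-\sigma_1t_1t_2t_3.
\]
Since $1\times\Pi^{-1}=-\Pi^{-1}$, we also have $P=-\tr(\Pi^{-1}D^\#\Pi)=-\sigma_2$.

\medskip
\noindent{\bf Step 2: The kernel of $K_x$.} A matrix $m$ lies in the kernel if and only if $m$, $\Pi m$ and $\Pi^{-1}Dm$ are symmetric. Since $(\Pi m)_{ij}=m_{i-1,j}$, the first two conditions say that $m_{ij}=c_{i+j}$ for some $c_0,c_1,c_2\in k$. In that case $(\Pi^{-1}Dm)_{ij}=z_{i+1}c_{i+j+1}$, and the third condition reads
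\[
(z_{i+1}-z_{j+1})\,c_{i+j+1}=0\qquad\text{for }i\neq j.
\]
The three pairs $\{i,j\}$ have distinct sums modulo $3$. So there is a nonzero solution exactly when two of the $z_i$ coincide.

\medskip
\noindent{\bf Step 3: The transpose.} We have $\tau(x)=(1,\Pi^{-1},D\Pi)$. Let $g\in\SL_3$ be the negative of the permutation matrix exchanging the first two basis vectors. Then $g\Pi g^{-1}=\Pi^{-1}$, and conjugation by $g$ takes $\tau(x)$ to
\[
\big(1,\ \Pi,\ \Pi^{-1}\cdot(\Pi g)D(\Pi g)^{-1}\big).
\]
The diagonal entries of $(\Pi g)D(\Pi g)^{-1}$ are an odd permutation of the $z_i$.

\medskip
\noindent{\bf Step 4: The nine matrices.} Put $D_1=\Pi^{-1}D\Pi$ and $D_2=\Pi D\Pi^{-1}$. These are the cyclic permutations of $D$, so
\[
D+D_1+D_2=\sigma_1\qquad\text{and}\qquad D^\#+D_1^\#+D_2^\#=\sigma_2.
\]
For traceless $m$ and $n$, the Cayley--Hamilton theorem gives $m\times n=mn+nm-\tr(mn)$. Using this and $1\times m=\tr(m)-m$, we find $x_1\times x_2=-x_2$, $x_1\times x_3=-x_3$ and $x_2\times x_3=-D_2$. The matrices~\eqref{eq: nine} fall into three rows:
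\[
\begin{array}{lll}
x_1=1,&x_2^\#\times x_3^\#=-D_2^\#,&x_1^\#\times(x_2\times x_3)=D_2-\sigma_1,\\[3pt]
x_2=\Pi,&x_1^\#\times x_3^\#=-D^\#\Pi,&x_2^\#\times(x_1\times x_3)=(D-\sigma_1)\Pi,\\[3pt]
x_3=D_1\Pi^{-1},&x_1^\#\times x_2^\#=-\Pi^{-1},&x_3^\#\times(x_1\times x_2)=(D_1^\#-\sigma_2)\Pi^{-1}.
\end{array}
\]
The rows consist of diagonal matrices multiplied by $1$, $\Pi$ and $\Pi^{-1}$, respectively. So the $9\times9$ determinant is, up to sign, a product of three $3\times3$ determinants. Each of these is equal to
\[
\pm\det\begin{pmatrix}1&1&1\\z_1&z_2&z_3\\z_2z_3&z_1z_3&z_1z_2\end{pmatrix}=\pm d(z).
\]
This completes the proof of Lemma~\ref{lem: test}.
\qed

%****************************************************************************
\end{document}
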